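\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newsavebox{\procbox}
\newenvironment{proc}
{\begin{center}\begin{lrbox}{\procbox}\begin{minipage}{14cm}}
{\end{minipage}\end{lrbox}\fbox{\usebox{\procbox}}\end{center}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Quantum Algorithms for the Triangle Problem\\ and Graph Collision via Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
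\maketitle

\begin{abstract}
We show that $\tilde O(n^{123/100})$ quantum queries to the adjacency matrix suffice to find a triangle in a graph on $n$ vertices, and that $\tilde O(n^{5/8})$ queries suffice for Graph Collision on any graph with $n$ vertices.
The best earlier exponents known to us are $5/4-1/7328$~\cite{cglpz} and $11/17$~\cite{cgklpz}.
Both algorithms come from solutions of the dual adversary program that are adapted to a distribution on negative inputs.
After some conditioning, either the bits in a neighborhood are correlated and can be sampled locally, or their sum is concentrated and a linear test applies.
\end{abstract}

\section{Introduction}

In the quantum query model an algorithm is charged only for reading its input, and it may read in superposition.
The complexity of a Boolean function in this model equals its general adversary bound up to a constant factor~\cite{rei11,lmrss}.
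This characterization has not settled even some functions whose positive inputs are certified by two or three bits.
We study two standard examples.
\begin{quote}
\textsc{Triangle}\\
\textit{Oracle Input:} The bits $z_{uv}$ describing the edges of an undirected graph on $n$ vertices.\\
\textit{Output:} Three pairwise adjacent vertices, or the answer that there are none.
\end{quote}
\begin{quote}
\textsc{Graph Collision}$(G)$, for a known graph $G$ on $n$ vertices\\
\textit{Oracle Input:} One bit $z_u$ for each vertex $u$.\\
\textit{Output:} An edge $uv$ of $G$ with $z_u=z_v=1$, or the answer that there is none.
\end{quote}

Magniez, Santha and Szegedy~\cite{mss} introduced the second problem, solved it with $\tilde O(n^{2/3})$ queries, and derived the bound $\tilde O(n^{13/10})$ for the first.
Learning graphs lowered the exponent of \textsc{Triangle} to $35/27$~\cite{bel12} and then to $9/7$~\cite{lms}.
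Le Gall~\cite{lg14} reached $5/4$, and Carette, Lauri\`ere and Magniez~\cite{clm} removed his logarithmic factors.

The exponents $2/3$ and $5/4$ were passed only this year.
Cornelissen, Gilani, Kintali, Le Gall, Patro and Zhou~\cite{cgklpz} solved \textsc{Graph Collision} with $\tilde O(n^{11/17})$ queries.
Building on that work, Cornelissen, Gilani, Le Gall, Patro and Zhou~\cite{cglpz} obtained $\tilde O(n^{5/4-1/7328})$ for \textsc{Triangle}.
They also mention a separate record of further refinements, and concurrent work of Magniez.
We have seen neither, so we compare with the bound proved in~\cite{cglpz}.
In the other direction, \textsc{Triangle} needs $\Omega(n^{13/12})$ queries~\cite{cgz}.

Our main result is an algorithm for \textsc{Triangle} with $\tilde O(n^{123/100})=\tilde O(n^{5/4-1/50})$ queries (\textbf{Theorem~\ref{thm:tri}}).
On the way we solve \textsc{Graph Collision} with $\tilde O(n^{5/8})$ queries (\textbf{Theorem~\ref{thm:gc}}), and this extends to every function with $1$-certificates of size two (\textbf{Corollary~\ref{cor:cert}}).
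We bound only queries, and make no claim about time or memory.

By convexity we may assume that the negative input comes from a known distribution.
We read a random sample of the bits, after which every bit is correlated with few others.
Now consider the number of marked neighbors of a vertex.
If its variance is large, the neighbors form correlated clusters, and we sample one cluster at a time.
If its variance is small, an endpoint of a collision is an outlier, unless it belongs to many collisions.
We test for outliers by a linear function of the input, which signed weights let us apply cheaply.
For \textsc{Triangle} we combine this with vertex labels that predict the edges, and we choose the roles of the three vertices according to these predictions.

Several ingredients come from earlier work.
Conditioning to reduce correlations is the pinning method of~\cite{mon08,brs,rt12}.
A dichotomy between dense local pieces and predictable neighbor counts already drives~\cite{cgklpz}, where it is based on common neighbors and least squares estimation.
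Our outer search and the sampling of common neighbors are Le Gall's~\cite{lg14}.
Graph collision with queried edges, the setting of Section~\ref{sec:corr}, is from~\cite{cglpz}.
Savings on sparse inputs appear in~\cite{bel12k,clm}, and signed weights were used by Belovs~\cite{bel12k} for $k$-distinctness.

\section{Preliminaries}

\subsection{Query Model}

We treat the decision problems.
The search versions follow with $\tilde O(1)$ calls, by a binary search for the shortest prefix of the input that is positive when padded with zeros.
Its last bit belongs to a solution, and Grover search finds the rest.

The letter $x$ denotes a positive input, $y$ a negative input, and $z$ either.
Let $y$ have a distribution $\mu$ of full support.
For a real matrix $K(x,y)$, let $\cost(K)^2$ be the infimum of
$$\Big(\max_x\sum_e\|\phi_{x,e}\|^2\Big)\Big(\E_y\sum_e\|\chi_{y,e}\|^2\Big)
\qquad\text{subject to}\qquad
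K(x,y)=\sum_{e:\,x_e\ne y_e}\langle\phi_{x,e},\chi_{y,e}\rangle ,$$
where $e$ ranges over input positions.
The two sums of squared norms are the \emph{positive} and \emph{negative sizes}.
Rescaling and taking direct sums shows that $\cost$ is subadditive.

\begin{fact}\label{f:minimax}
If the all-ones matrix has cost at most $Q$ for every $\mu$, then the bounded error quantum query complexity is $O(Q)$.
\end{fact}
\begin{proof}
A solution for the all-ones matrix with all positive sizes at most $1$ and all negative sizes at most $W$ gives an algorithm with $O(\sqrt W)$ queries~\cite{rei11,lmrss}.
Over solutions with positive sizes at most $1$, the vectors of negative sizes form a convex set, by direct sums.
Suppose that it has no vector with all coordinates below $3Q^2$.
A separating hyperplane then gives a distribution under which every such solution has mean negative size at least $3Q^2$.
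Averaging this distribution with the uniform one contradicts the hypothesis.
\end{proof}

\subsection{Notations}

From now on $\mu$ is fixed and $n$ is large.
We write $\lesssim$ for inequality up to a factor polylogarithmic in $n$ and independent of $\mu$.

All our random choices form the \emph{seed} $\omega$, which is independent of $y$.
Unless a subscript says otherwise, expectations are over both $y$ and $\omega$.
\emph{Data} is a function $D(z,\omega)$, and $[D]$ is the indicator of $D(x,\omega)=D(y,\omega)$.
We say that $D$ \emph{determines} an object if the object is a function of $D$ and $\omega$.
Conditioning on $D$ includes conditioning on $\omega$.
A conditional expectation given $D$ is determined by $D$, so it can also be evaluated on $x$.
We set it to zero on values of $D$ that no negative input produces.

A \emph{weight} is a real function $A(x,\omega)$. We put
$$\|A\|^2=\max_x\E_\omega A^2,\qquad K(A,D)=\E_\omega\big(A\,[D]\big).$$
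To apply Fact~\ref{f:minimax} it is enough to bound the cost of $K(A,\emptyset)$ for one indicator $A$ with $\E_\omega A\ge1/2$ for all $x$, since we can then rescale the rows.
We often split a weight into $\tilde O(1)$ parts according to cases that depend on $(x,\omega)$.
Each part has norm at most $\|A\|$, so the cases can be treated separately.

\subsection{Quantum Subroutines}

Our subroutines are operations on adversary solutions, in the style of learning graphs~\cite{bel12,clm}.

\begin{definition}[Price]
Data $D'$ has \emph{price} $P$ given $D$ if, for every seed, the matrix $[D](1-[D'])$ has a solution with positive sizes at most $1$, and the negative size, averaged over $y$ and $\omega$, is at most $P^2$.
\end{definition}

Prices add when data is read in succession, and do not increase when more data is given.
In particular, suppose that each $D_v$ has price $P$ given $D$, and that $I$ is chosen by a part of the seed on which these data do not depend.
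Then $(D_v)_{v\in I}$ has price $P\sqrt{\E|I|^2}$.
The next lemma is a form of the decision tree bound of~\cite{ll16,bt20}; see also~\cite[Lemma~2.11]{cglpz}.

\begin{lemma}\label{l:read}
Let $D$ determine a decision tree of polynomial depth, whose nodes have $\tilde O(1)$ colors.
Suppose that on $y$ it makes $R_\theta$ queries of color $\theta$, of which $I_\theta$ return $1$.
Then its transcript has price $P$ given $D$, where $P^2\lesssim\sum_\theta\E\,R_\theta(I_\theta+1)$.
\end{lemma}
\begin{proof}
Take orthonormal vectors $\ket{t,0},\ket{t,1}$ for the nodes $t$, with separate trees for different values of $D$.
Suppose that $t$ queries $e$, and that this is the $i$th query of its color, after $j$ ones of that color.
Put $\lambda_0=i$ and $\lambda_1=j+1$.
If $x$ reaches $t$, add $\lambda_{x_e}^{-1/2}\ket{t,x_e}$ to $\phi_{x,e}$.
If $y$ reaches $t$, add $\lambda_{1-y_e}^{1/2}\ket{t,1-y_e}$ to $\chi_{y,e}$.
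Only the node where the two paths separate contributes, and it contributes $1$.
Each color adds $O(\log n)$ to the positive size and at most $2R_\theta(I_\theta+1)$ to the negative size.
\end{proof}

A \emph{coin of rate} $\pi$ is a bit of the seed that has mean $\pi$ and is independent of the rest.

\begin{lemma}\label{l:rules}
The following three rules hold.
\begin{description}\setlength{\itemsep}{0pt}
\item[Load.] If $D'$ has price $P$ given $D$, then $K(A,D)-K(A,(D,D'))$ has cost at most $\|A\|P$.
\item[Plant.] Let $\sigma_i$ be coins of rate $\pi$, let $\omega^i$ be $\omega$ with $\sigma_i$ set to $1$, and fix an index $i(x)$ for each $x$.
Let $D_i$ have price $P_i$ given $D$.
Suppose that, whenever $A(x,\omega)\ne0$ and $i=i(x)$, the value of $[D]$ at $\omega^i$ equals that of $[D][D_i]$ at $\omega$.
Then there is a weight $A'$ with
$$\|A'\|^2\le\|A\|^2/\pi,\qquad\cost\big(K(A,D)-K(A',D)\big)^2\le\|A\|^2\sum_iP_i^2 .$$
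It is supported on pairs $(x,\omega^{i(x)})$ with $A(x,\omega)\neq0$.
\item[Guess.] For positions $e_i$ determined by the seed, and real $A_i(x,\omega)$ and $B_i(y,\omega)$,
$$\cost\Big(\E_\omega\,[D]\sum_iA_iB_i\one[x_{e_i}\ne y_{e_i}]\Big)^2\le\Big(\max_x\E_\omega\sum_iA_i^2\Big)\Big(\E\sum_iB_i^2\Big).$$
\end{description}
\end{lemma}
\begin{proof}
We give vectors for each seed. The solution is their direct sum, with both sides scaled by $\sqrt{\Pr(\omega)}$.
For \textbf{Load}, multiply the positive vectors in the definition of price by $A$.
For \textbf{Guess}, put $A_i\ket{i,D(x,\omega)}$ and $B_i\ket{i,D(y,\omega)}$ at position $e_i$.

For \textbf{Plant}, let $i=i(x)$, let $\bar A$ be the average of $A$ over $\sigma_i$, and put $A'=\sigma_i\bar A/\pi$.
Jensen's inequality bounds $\|A'\|$, and $K(A',D)=\E_\omega A[D][D_i]$.
For the difference of the two matrices, $y$ uses the direct sum of its vectors for all the $D_i$.
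The input $x$ uses $A$ times its vectors for $D_{i(x)}$.
\end{proof}

When we apply \textbf{Guess} without naming the $A_i$, the index that describes the certificate of $x$ gets the current weight, and the other indices get zero.

\section{Correlation Approach}\label{sec:corr}

\subsection{Preparation}

The following setting serves both problems. Its parameters are $1\le\ell\le\Lambda$ and
$$N=\ell\Lambda^2\le n,\qquad q=\ell\Lambda=\sqrt{N\ell},\qquad p_0=(\ell/\Lambda)^2 .$$
The seed determines a set $S\subseteq[n]$ with $\E|S|^2=O(N^2)$.
It also determines the positions of input bits $z_u$ and $z_{uv}=z_{vu}$, for $u,v\in S$.
Negative inputs satisfy $y_uy_vy_{uv}=0$.
Each $x$ comes with two distinct vertices $a,b$.
We have data $D$, which determines a symmetric set $\cH\subseteq S^2$ with
\begin{equation}\label{e:wedge}
\E\sum_{(u,v)\in\cH}y_uy_v\lesssim q^2 .
\end{equation}
A weight $A$ is \emph{admissible} if on its support $|S|\le4N$, $(a,b)\in\cH$ and $x_a=x_b=x_{ab}=1$.
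It is \emph{cheap} if $\cost(K(A,D))\lesssim q\|A\|$.
These notions are symmetric in $a$ and $b$.
On seeds with $|S|>4N$ we take all sets and sums below to be empty.

We condition on a part $D_0$ of $D$, and write
$$p_u=\Pr(y_u=1\mid D_0),\qquad r_{uv}=\frac{\Pr(y_u=y_v=1\mid D_0)}{p_up_v}-1 .$$
For a power of two $\theta\le 1$, the vertex $u$ has \emph{class} $\theta$ if $p_u\ge p_0$ and $\theta/2<p_u\le\theta$.
When $D_0$ determines sets $\Delta_u\subseteq S$, we put
$$h_u(z)=\sum_{v\in\Delta_u}z_v,\qquad\bar h_u=\sum_{v\in\Delta_u}p_v ,$$
and we omit from sums the terms with $\bar h_u=0$.

We start with two ways to finish a computation.
The first applies when $(a,b)$ lies in a short list.

\begin{lemma}\label{l:list}
Let $D$ determine sets $\Gamma_u\subseteq S$, and let $A$ be admissible with $b\in\Gamma_a$ on its support. Then
$$\cost(K(A,D))^2\lesssim\|A\|^2\Big(N+\E\sum_uy_u|\Gamma_u|\Big).$$
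If also $h_a(x)\ge\bar h_a/2\ge1/4$ on the support, the same holds with $y_uh_u(y)/\bar h_u$ in place of $y_u$.
\end{lemma}
\begin{proof}
Apply \textbf{Guess} to the three terms of
\begin{equation}\label{e:three}
1=(1-y_a)+y_a(1-y_b)+y_ay_b(1-y_{ab}).
\end{equation}
Use $B_u=1$ for the first. Use $B_{uv}=y_u$ and $B_{uv}=y_uy_v$, with $v\in\Gamma_u$, for the other two.

For the second claim write
$$1=\sum_{w\in\Delta_a}\frac{x_w(1-y_w)}{h_a(x)}+\sum_{w\in\Delta_a}\frac{x_wy_w}{h_a(x)} .$$
The first sum has squared cost $O(\|A\|^2N)$, by \textbf{Guess} with $A_w=Ax_w/h_a(x)$ for $w\in\Delta_a$, and $B_w=1$.
Multiply the second sum by~\eqref{e:three}, and add $w\in\Delta_u$ to each of the three kinds of index.
The positive side gets the factors $x_w\sqrt{\bar h_a}/h_a(x)$, whose squares sum to at most $2$.
The negative side gets the factors $y_w/\sqrt{\bar h_u}$, whose squares sum to $h_u(y)/\bar h_u$.
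The last quantity has conditional mean $1$, so the first term of~\eqref{e:three} still contributes $O(\|A\|^2N)$.
\end{proof}

The second applies when $a$ lies in many clusters that $b$ can point to.

\begin{lemma}\label{l:cluster}
Let $D$ determine sets $U_w\subseteq S$ for $w\in[M]$, with $|U_w|\le V$ and $\E\sum_{u\in U_w}y_u\le\theta V$, where $\theta\le1$.
Let it also determine sets $Z_v\subseteq[M]$ of size at most $d$, for $v\in S$.
Let $A$ be admissible, and suppose that on its support $a\in U_w$ for at least $g$ elements $w\in Z_b$, where $g$ is a positive integer.
Then for $0<\pi\le1$,
$$\cost(K(A,D))^2\lesssim\|A\|^2\Big(\frac Mg\big(\pi^2V^2\theta+V\big)+\frac{Nd}{g\pi}+q^2\Big).$$
\end{lemma}
\begin{proof}
Let $W_{uv}$ consist of the first $g$ elements $w\in Z_v$ with $u\in U_w$, and let it be empty if there are fewer.
Add a uniform $w\in[M]$ to the seed and multiply $A$ by $(M/g)\one[w\in W_{ab}]$.
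This preserves the matrix and multiplies $\|A\|^2$ by $M/g$.

Take new coins $\sigma_u$ of rate $\pi$.
Load the bits $z_u$ with $u\in U_w$ and $\sigma_u=1$, and then plant $a$.
By Lemmas~\ref{l:read} and~\ref{l:rules}, these steps account for the first term.
The new weight has squared norm at most $\|A\|^2M/(g\pi)$.

On its support, agreement of the data implies $y_a=1$, and so $1=(1-y_b)+y_ay_b(1-y_{ab})$.
Apply \textbf{Guess} with $B_v=\one[w\in Z_v]$, and with $B_{uv}=y_uy_v\sigma_u\one[w\in W_{uv}]$ for $(u,v)\in\cH$.
The expected sums of squares are $O(Nd/M)$ and, by~\eqref{e:wedge}, $\tilde O(q^2\pi g/M)$.
\end{proof}

Taking $M=d=g=1$, $V=4N$ and $\pi=1/\ell$ gives the following special case.

\begin{fact}\label{f:sparse}
Let $D$ determine $U\subseteq S$ with $\E\sum_{u\in U}y_u\lesssim p_0N$.
Then every admissible weight supported on $a\in U$ is cheap.
\end{fact}

We turn to the choice of $D_0$.
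For a probability $p$ write $\hat p=p+p_0$.
If $p'$ is a random probability with mean $p$, then
\begin{equation}\label{e:drop}
\ln\hat p-\E\ln\hat p'=\E\,\psi(\hat p'/\hat p-1),\qquad\text{where }\psi(s)=s-\ln(1+s).
\end{equation}
We have $\psi(s)\ge\frac14\min(s^2,|s|)$, and $\psi(s)\ge\frac16$ for $s\le-\frac12$.

\begin{lemma}\label{l:mart}
Let $(p^t)$ be a martingale in $[0,1]$, and let $\delta_t$ be the conditional expectation at time $t$ of $\ln\hat p^t-\ln\hat p^{t+1}$.
Call $t$ a \emph{halving} if $\hat p^{t}<\hat p^{t-1}/2$.
Each of $\sum_t\delta_t$ and the number of halvings exceeds $\log^3n$ with probability at most $n^{-10}$.
\end{lemma}
\begin{proof}
Let $H=6\ln(2n)$.
The values $\ln\hat p$ lie in an interval of length $H/6$.
By~\eqref{e:drop}, both quantities are sums of adapted terms in $[0,H]$, and from any stopping time on the expected remaining sum is at most $H$.
By Markov's inequality, a sum that has just passed $3iH$ goes on to pass $3(i+1)H$ with probability at most $1/2$.
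Hence it passes $3iH$ with probability at most $2^{-i}$.
\end{proof}

The next procedure uses estimates $\eta_w\in[p_0,2]$, which may depend on earlier data.
We require that for every seed, every step and every $\theta$,
\begin{equation}\label{e:calib}
\Pr\nolimits_y(y_w=1\text{ and }\eta_w\le\theta)\le\theta .
\end{equation}
This holds whenever $\eta_w$ is $p_0$ plus a conditional probability of $y_w=1$.

\begin{proc}
\textbf{Pinning}$(S,\eta)$
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Let $T=\lceil n/\ell\rceil$. Draw independent uniform $w_t\in[n]$ and $\xi_t\in[0,1]$ for $1\le t\le T$.
\item Draw a uniform $\tau\in\{0,\dots,T-1\}$.
\item For $t=1,\dots,\tau$: read $z_{w_t}$ if $w_t\in S$ and $\xi_t\le\sqrt{p_0/\eta_{w_t}}$.
\end{enumerate}
\end{proc}

Only finitely many thresholds are compared with $\xi_t$, so the seed can be taken finite.

\begin{fact}\label{f:pinprice}
The transcript of \textbf{Pinning} has price $\tilde O(q)$.
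\end{fact}
\begin{proof}
Color a query by the power of two $\theta$ with $\theta/2<\eta_w\le\theta$.
Let $R$ count the $t\le T$ with $w_t\in S$ and $\xi_t\le\sqrt{2p_0/\theta}$.
For each seed, $R_\theta\le R$, and $\E_yI_\theta\le\theta R$ by~\eqref{e:calib}.
Given $S$, the variable $R$ is binomial with mean $O(|S|/(\Lambda\sqrt\theta))$.
So $\E R(\theta R+1)=O(q^2+q/\sqrt{p_0})=O(q^2)$, and Lemma~\ref{l:read} applies.
\end{proof}

We take $D_0=D^\tau$, for an increasing sequence of data $D^0,D^1,\dots,D^T$.
Here $D^t$ contains the bits read in the first $t$ steps and determines the estimates for step $t+1$.
It does not depend on $\tau$ or on later draws.
For $u\in S$ let $\delta_t(u)$ be as in Lemma~\ref{l:mart} for $p^t=\Pr(y_u=1\mid D^t)$, where the expectation also averages over the next draw.
We call $u$
\begin{itemize}\setlength{\itemsep}{0pt}
\item \emph{wild} if $\sum_{t\le\tau}\delta_t(u)>\log^3n$, and \emph{light} if $\delta_\tau(u)\le(\log^9n)/T$;
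\item \emph{exposed} if $p_u\ge p_0$ and the estimate for step $\tau+1$ satisfies $\eta_u\le8p_u$;
\item \emph{good} if it is light and exposed.
\end{itemize}
All these properties are determined by $D_0$.

\begin{lemma}\label{l:pin}
\begin{enumerate}\setlength{\itemsep}{0pt}
\item For every input and every choice of the rest of the seed, the probability over $\tau$ that $u$ is neither light nor wild is at most $\log^{-6}n$.
\item An admissible weight is cheap if $a$ or $b$ is wild on its support.
\item If $u$ is good, then $\sum_{w\text{ exposed}}\sqrt{p_w}\,\min(r_{uw}^2,|r_{uw}|)\lesssim\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
The times at which $u$ is not wild form an initial segment, on which the $\delta_t(u)$ sum to at most $\log^3n$. This gives the first claim.
For the second, use Lemma~\ref{l:list} with $\Gamma_u=S$ for wild $u$ and $\Gamma_u=\emptyset$ otherwise, together with Lemma~\ref{l:mart}.

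For the third, the next step reads an exposed $w$ with probability at least $\ell/(n\Lambda\sqrt{8p_w})$.
The answer is $1$ with probability $p_w$, and this answer multiplies $p_u$ by $1+r_{uw}$.
By concavity, revealing further data can only increase the expected drop of $\ln\hat p_u$.
Therefore
$$\delta_\tau(u)\ge\frac{\ell}{\sqrt8\,n\Lambda}\sum_{w\text{ exposed}}\sqrt{p_w}\;\psi(r_{uw}p_u/\hat p_u).$$
It remains to use $p_u/\hat p_u\ge1/2$ and $\delta_\tau(u)\lesssim\ell/n$.
\end{proof}

\subsection{Graph Collision Problem}

Fix classes $\alpha\le\beta$ and a set $\cE\subseteq S^2$ determined by $D_0$.
Call $(u,v)\in\cE$ \emph{repulsive} if $u$ and $v$ are good, have classes $\alpha$ and $\beta$ respectively, and satisfy $r_{uv}\le-1/2$.
Given sets $\Delta_u$, call $(a,b)$ \emph{crowded} if $b\in\Delta_a$ and $h_a(x)\ge\bar h_a/2\ge1/4$.
Both theorems rest on the next lemma.

\begin{lemma}\label{l:main}
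Assume that $\Lambda^2\le512\,\ell^4\beta^3$ or $\Lambda^2\le\ell^3$.
Then $D_0$ determines sets $\Delta_u\subseteq\{v:(u,v)\text{ is repulsive}\}$ with the following property.
An admissible weight is cheap if on its support $(a,b)$ is repulsive and not crowded.
\end{lemma}

\begin{theorem}\label{thm:gc}
For every graph $G$ on $n$ vertices, \textsc{Graph Collision}$(G)$ has bounded error quantum query complexity $\tilde O(n^{5/8})$.
\end{theorem}
\begin{proof}
Take $S=[n]$, $\ell=n^{1/4}$ and $\Lambda=n^{3/8}$.
Then $N=n$, $q=n^{5/8}$ and $\Lambda^2=\ell^3$.
Let $z_{uv}$ be the adjacency matrix of $G$, viewed as dummy input bits on which all inputs agree.
Let $\cH=\cE$ be the set of edges, and let $ab$ be a collision of $x$.
Let $D=D_0$ be the transcript of \textbf{Pinning}, with $\eta_w$ equal to $p_0$ plus the current conditional probability of $y_w=1$.

Let $A$ indicate that each of $a,b$ is light or wild.
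By Lemma~\ref{l:pin}, $\E_\omega A\ge1/2$.
Loading $D$ costs $\tilde O(q)$, so it is enough to show that $A$ is cheap.

Lemma~\ref{l:pin} covers the case of a wild vertex, and Fact~\ref{f:sparse} covers the case $\min(p_a,p_b)<p_0$.
Otherwise $a$ and $b$ are good.
Split according to their classes, and exchange their names if necessary so that $\alpha\le\beta$.
Since $r_{ab}=-1$, the pair is repulsive.
If it is not crowded, apply Lemma~\ref{l:main}.
If it is crowded, apply the second part of Lemma~\ref{l:list} with $\Gamma_u=\Delta_u$.
The sum there vanishes, because $y_uh_u(y)=0$ on negative inputs.
\end{proof}

The reduction of~\cite[Section~5]{cgklpz} turns a function with $1$-certificates of size two into \textsc{Graph Collision}, with one vertex for each pair of a position and a symbol.
It yields the following.

\begin{corollary}\label{cor:cert}
A partial Boolean function on $\Sigma^n$ whose $1$-certificates have size at most two has quantum query complexity $\tilde O((n|\Sigma|)^{5/8})$.
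\end{corollary}

We now prove Lemma~\ref{l:main} from two facts.
The first deals with large variance.

\begin{fact}\label{f:peel}
Let $D_0$ determine sets $\Gamma_v$ of good vertices of class $\theta$. Let $0<\nu\le1$ satisfy
\begin{equation}\label{e:cond}
\theta\lesssim\nu,\qquad\theta\nu\ell\gtrsim1,\qquad\Lambda^2\lesssim\ell^4\nu^3 .
\end{equation}
Then $D_0$ determines sets $\Delta_v\subseteq\Gamma_v$ such that
\begin{enumerate}\setlength{\itemsep}{0pt}
\item if $\Delta_v\neq\emptyset$, then $|\Delta_v|>\ell/\theta$ and $\Var(h_v(y)\mid D_0)\le4\nu\bar h_v^2$;
\item every admissible weight supported on $a\in\Gamma_b\setminus\Delta_b$ is cheap.
\end{enumerate}
\end{fact}
\begin{proof}
Start with $\Gamma=\Gamma_v$.
While $|\Gamma|>\ell/\theta$ and some $u\in\Gamma$ has $\sum_{w\in\Gamma}\max(r_{uw},0)\ge\nu|\Gamma|$, remove the first such $u$.
Let $\Delta_v$ be the final set if its size exceeds $\ell/\theta$, and the empty set otherwise.
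The conditional variance of $h_v(y)$ is
$$\sum_{u,w\in\Delta_v}p_up_wr_{uw}\le\theta^2\nu|\Delta_v|^2\le4\nu\bar h_v^2 .$$

The sum of $y_u$ over all final sets of size at most $\ell/\theta$ has mean at most $4N\ell=4q^2$.
So Lemma~\ref{l:list} applies if $a$ belongs to such a final set for $b$.

Otherwise $a$ was removed from a set of size in $(d/2,d]$, where $d>\ell/\theta$ is a power of two.
Let $Z_v$ be the first set of size at most $d$ in the process for $v$, or the empty set if there is none.
We have $r_{aw}\le2/\theta$, and the values below $\nu/2$ supply at most half of the sum that caused the removal.
Hence there is a power of two $s\in[\nu/4,2/\theta]$ such that $r_{aw}\ge s$ for at least $g$ vertices $w\in Z_b$, where
$$g\gtrsim\nu d/s\ge\nu\ell/(s\theta).$$
Split the weight according to $d$ and $s$.
For good $w$ of class $\theta$, let $U_w$ be the set of good $u$ of class $\theta$ with $r_{uw}\ge s$. Let the other $U_w$ be empty.
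By Lemma~\ref{l:pin}, these sets have size at most
$$V\lesssim\frac{\Lambda}{\sqrt\theta\,\min(s,s^2)} .$$
Number the elements of $S$, and apply Lemma~\ref{l:cluster} with $M=\lfloor4N\rfloor$ and $\pi=\min(1,s/(\nu\ell))$.
The second condition in~\eqref{e:cond} gives $\pi\gtrsim s/(\nu\ell)$, and so $d/(g\pi)\lesssim\ell$.
The other two conditions give
$$\frac Vg\lesssim\frac{\Lambda\sqrt\theta}{\ell\nu^2}\lesssim\frac{\Lambda}{\ell\nu^{3/2}}\lesssim\ell,
\qquad
\frac{\pi^2V^2\theta}{g}\lesssim\frac{\Lambda^2}{\ell^3\nu^3}\,\theta\max(s,1/s)\lesssim\ell .$$
Thus the squared cost is $\tilde O(\|A\|^2N\ell)$.
\end{proof}

The second fact is the linear test, which deals with small variance.

\begin{fact}\label{f:linear}
Let $\Lambda^2\le\ell^3$, and let the sets $\Delta_u$ be as in Fact~\ref{f:peel} with $\theta=\beta$ and $\nu=\ell/(\Lambda\sqrt\beta)$.
An admissible weight is cheap if on its support $b\in\Delta_a$ and $h_a(x)\le\bar h_a/2\lesssim\Lambda\sqrt\beta$.
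\end{fact}
\begin{proof}
Take new coins $\sigma_v$ of rate $\pi=1/(\Lambda\sqrt\beta)=\nu/\ell$.
Let $D'$ consist of the bits $z_v$ with $v$ of class $\beta$ and $\sigma_v=1$.
Its squared price is $\tilde O(\pi^2N^2\beta+N)=\tilde O(q^2)$, and we load it.

On the support of $A$, and for $y$ with $[D]=1$, define
$$\Theta=\frac{\bar h_a-h_a(y)}{\bar h_a-h_a(x)}=1-\sum_{v\in\Delta_a}\lambda_v\one[x_v\ne y_v],
\qquad\text{where }\lambda_v=\frac{1-2x_v}{\bar h_a-h_a(x)} .$$
Since $\bar h_a\ge\beta|\Delta_a|/2$, $|\Delta_a|>\ell/\beta$ and $\sqrt\beta\ge\ell/\Lambda$, we have
\begin{equation}\label{e:lambda}
\frac1\pi\sum_v\lambda_v^2\le\frac{16}{\pi\beta\ell}=\frac{16\Lambda}{\ell\sqrt\beta}\le\frac{16\Lambda^2}{\ell^2}\le16\ell .
\end{equation}
We can also write $\Theta=\rho B_a$, where $\rho=\bar h_a/(\bar h_a-h_a(x))\le2$ and $B_u=1-h_u(y)/\bar h_u$.
The variance bound says that $\E\sum_uB_u^2\le16\nu N$.

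For fixed $x,y$ and $v\in\Delta_a$, the indicator $[D']$ depends on $\sigma_v$ only through the factor $1-\sigma_v\one[x_v\ne y_v]$.
Averaging over this coin gives
\begin{equation}\label{e:score}
\E_\sigma\,[D']\,\one[x_v\ne y_v]=\E_\sigma\,[D']\,(1-\sigma_v/\pi).
\end{equation}
So a linear function of the differences between $x$ and $y$ can be replaced by a signed weight that does not depend on $y$.

We multiply $A[D][D']$ by
$$1=(1-\Theta)+\Theta(1-y_b)+\Theta y_b(1-y_a)+\Theta y_ay_b(1-y_{ab})$$
and apply \textbf{Guess} to each term. We state the squared costs divided by $\|A\|^2$.

For the first term take $A_v=A\lambda_v$, and coefficients $1$ on the negative side.
By~\eqref{e:lambda} this gives $O(\ell N)$.

In the second term, \eqref{e:score} lets us replace $\Theta$ by $1-\sum_v\lambda_v(1-\sigma_v/\pi)$.
Its second moment over the coins is at most $1+16\ell$.
We absorb it into the weight, and again get $O(\ell N)$.

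In the third term, \eqref{e:score} lets us replace the factor $y_b$ by $\sigma_b/\pi$.
We use the weight $A\rho\sigma_b/\pi$ and the coefficients $B_u$.
This gives $O(\nu N/\pi)=O(\ell N)$.

For the fourth term let $I_u=\sum_{v\in\Delta_u}\sigma_vz_v$, which is determined by $(D,D')$.
We use the weight $A\rho\sqrt{1+I_a}$ and the coefficients $B_{uv}=B_uy_uy_v/\sqrt{1+I_u}$, for $v\in\Delta_u$.
On $x$ we have $\E_\sigma(1+I_a)=1+\pi h_a(x)\lesssim1$.
On $y$ the variable $I_u$ is binomial with parameters $h_u(y)$ and $\pi$, so $h_u(y)\,\E_\sigma(1+I_u)^{-1}\le1/\pi$.
Hence $\E\sum B_{uv}^2\le\E\sum_uB_u^2/\pi=O(\ell N)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:main}]
By Lemma~\ref{l:pin}, every $u$ satisfies
\begin{equation}\label{e:degree}
|\{v:(u,v)\text{ is repulsive}\}|\lesssim\Lambda/\sqrt\beta .
\end{equation}

Suppose first that $\Lambda^2\le512\,\ell^4\beta^3$. We take all $\Delta_u$ empty.
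If $\alpha\beta\ell<1$, the sum of $y_u$ over repulsive pairs $(u,v)$ has mean
$$\tilde O(N\alpha\Lambda/\sqrt\beta)=\tilde O\big(N\Lambda/(\ell\beta^{3/2})\big)=\tilde O(N\ell),$$
and Lemma~\ref{l:list} applies.
Otherwise~\eqref{e:cond} holds with $\theta=\alpha$ and $\nu=\beta/32$.
Apply Fact~\ref{f:peel} to $\Gamma_v=\{u:(u,v)\text{ is repulsive}\}$.
For any nonempty $\Delta_v\subseteq\Gamma_v$, the conditional covariance of $y_v$ and $h_v(y)$ is at most $-p_v\bar h_v/2$.
By Cauchy--Schwarz,
$$\Var(h_v(y)\mid D_0)\ge p_v\bar h_v^2/4>4\nu\bar h_v^2 .$$
So the sets given by Fact~\ref{f:peel} are empty, and the weight is cheap.

Suppose now that $\ell^4\beta^3\le\Lambda^2\le\ell^3$.
Put $\theta=\beta$ and $\nu=\ell/(\Lambda\sqrt\beta)\le1$.
Conditions~\eqref{e:cond} hold, because
$$\frac\beta\nu=\frac{\beta^{3/2}\Lambda}{\ell}\le\frac{\Lambda^2}{\ell^3}\le1,\qquad
\beta\nu\ell\ge\frac{\ell^3}{\Lambda^2}\ge1,\qquad
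\ell^4\nu^3=\frac{\ell^7}{\Lambda^3\beta^{3/2}}\ge\frac{\ell^9}{\Lambda^4}\ge\Lambda^2 .$$
Apply Fact~\ref{f:peel}, with $a$ and $b$ exchanged, to $\Gamma_u=\{v:(u,v)\text{ is repulsive}\}$.
This defines the $\Delta_u$ and covers the case $b\notin\Delta_a$.
If $b\in\Delta_a$, then $\bar h_a>\ell/2\ge1/2$.
As the pair is not crowded, $h_a(x)<\bar h_a/2$.
Finally $\bar h_a\lesssim\Lambda\sqrt\beta$ by~\eqref{e:degree}, so Fact~\ref{f:linear} applies.
\end{proof}

\section{Triangle Problem}

\subsection{Preparation}

Let $Q=n^{1.23}$, $k=n^{0.54}$ and $\Lambda=\sqrt k$.
Let $\epsilon_0$ be the least power of two that is at least $n^{-0.12}$.
For each power of two $\epsilon\in[\epsilon_0,2]$, which serves as a guess for the edge density, we set
$$\ell=\frac{n^{0.15}}{\sqrt\epsilon},\quad N=\frac{n^{0.69}}{\sqrt\epsilon},\quad q=\frac{n^{0.42}}{\sqrt\epsilon},\quad p_0=\frac{n^{-0.24}}{\epsilon},\quad\kappa=k\sqrt\epsilon,\quad m=\frac nN=n^{0.31}\sqrt\epsilon .$$
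These values agree with the definitions of Section~\ref{sec:corr}. They satisfy
\begin{equation}\label{e:param}
N\kappa=m\sqrt n\,q=Q,\qquad N^2/k=q^2,\qquad q\le\kappa,\qquad\sqrt{mn}\,\kappa\le Q,\qquad m\sqrt n\,N^2\le Q^2 .
\end{equation}

The next procedure builds global data $\sG^j$ and, for each vertex $v$, a fine label $\sF^j_v$ and a coarse label $\sC^j_v$.
All are empty for $j=0$.
With the convention $z_{vv}=0$, the \emph{prediction} for an ordered pair is
$$\hat p^j(u,v)=p_0+\Pr(y_{uv}=1\mid\sG^j,\sF^j_u,\sC^j_v).$$
Let $J=\lceil7\log^3n\rceil$.
The rates $\pi_j\in[1/m,2/m]$ are fixed, one stage after another, in Fact~\ref{f:unstable}.

\begin{proc}
\textbf{Labeling}$(\epsilon)$\smallskip

For $j=1,\dots,J+1$, with new randomness:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Choose a \emph{pool} $S_j\subseteq[n]$ by coins of rate $\pi_j$.
\item For each power of two $\theta\in[p_0,8]$, choose a list $X_{j,\theta}$ of independent uniform vertices. Its length is uniform in $\{0,\dots,\lceil\kappa/\sqrt\theta\rceil-1\}$.
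\item Obtain $\sF^j_u$ from $\sF^{j-1}_u$ by adding, for each $\theta$, the bits $z_{uw}$ with $w\in X_{j,\theta}$ and $\hat p^{j-1}(u,w)\le\theta$.
\item Obtain $\sC^j_v$ from $\sC^{j-1}_v$ by running \textbf{Pinning} on the bits $(z_{wv})_{w\in S_j}$, with $\eta_w=\hat p^{j-1}(w,v)$. Use the same draws and the same $\tau$ for all $v$.
\item Obtain $\sG^j$ from $\sG^{j-1}$ by adding $\sF^j_u$ for $u\in S_j$, and $\sC^j_w$ for $w\in\bigcup_\theta X_{j,\theta}$.
\end{enumerate}
\end{proc}

Labels are defined for all vertices, but only some of them will be loaded.

\begin{lemma}\label{l:labels}
The data $\sG^j$ has price $\tilde O(Q)$.
Given $\sG^j$, a fine label has price $\tilde O(\kappa)$ and a coarse label has price $\tilde O(q)$.
\end{lemma}
\begin{proof}
For each $\theta$, Step~3 considers at most $\kappa/\sqrt\theta$ positions.
Each is read and found to be $1$ with probability at most $\theta$.
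By Lemma~\ref{l:read} the squared price is $\tilde O(\kappa^2+\kappa/\sqrt{p_0})=\tilde O(\kappa^2)$.
Step~4 has price $\tilde O(q)$ by Fact~\ref{f:pinprice}.
There are $\tilde O(1)$ stages, which proves the claim on labels.

To pass from $\sG^{j-1}$ to $\sG^j$, first read the old fine labels of the pool and the old coarse labels of the lists.
These determine the positions in Steps~3 and~4 for the same vertices, which we read next.
The price is $\tilde O(N\kappa+q\kappa/\sqrt{p_0})$, and $q/\sqrt{p_0}=k\le N$.
\end{proof}

We also note how $\sG^j$ depends on the choices of stage $j$.
Adding a vertex to $S_j$, or appending one to a list, only adds data.
If $u$ is not among the draws $w_t$ of Step~4, then adding $u$ to $S_j$ changes no label, and adds exactly $\sF^j_u$ to $\sG^j$.

\subsection{Algorithm and Analysis}

Run \textbf{Labeling}$(\epsilon)$ independently for all $\epsilon$, and fix a triangle in each $x$.
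Call a seed \emph{regular} for $x$ if the following hold in every labeling and every stage $j$.
\begin{itemize}\setlength{\itemsep}{0pt}
\item $|S_j|\le3N$, and no vertex of the triangle is in $S_j$ or among the draws $w_t$.
\item For every naming $a,b,c$ of the triangle, after $a$ and $b$ are added to $S_j$, each of them is light or wild for the bits $z_u=z_{uc}$.
Here $D^t$ is $(\sG^j,\sC^j_c)$ with Step~4 of stage $j$ stopped at time $t$.
\end{itemize}
There are $O(\log^4n)$ stages in all.
By Lemma~\ref{l:pin}, a Chernoff bound and a union bound, a seed is regular with probability $1-o(1)$, for every $x$.

Call the triangle \emph{sparse} at a stage $0\le i\le J$ of \textbf{Labeling}$(\epsilon)$ if its six predictions $\hat p^i$ are at most $\epsilon$.
This always holds for $\epsilon=2$.
Given $x$ and a regular seed, take the least $\epsilon\in[\epsilon_0,1]$ such that the triangle is sparse at some stage $i$ of \textbf{Labeling}$(2\epsilon)$.
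We mark the objects of that stage with a star, and put
$$z^*_{uv}=z_{uv}\,\one[\hat p^*(u,v)\le2\epsilon].$$
Then $x^*$ contains the triangle in both directions, and $\Pr_y(y^*_{uv}=1)\le2\epsilon$ for every pair and every seed.

Objects without a star refer to \textbf{Labeling}$(\epsilon)$.
We choose a stage $j$ of it, and name the vertices of the triangle, by the first case that applies.
\begin{description}\setlength{\itemsep}{0pt}
\item[Case I.] $\epsilon=\epsilon_0$. Take $j=1$ and any naming.
\item[Case II.] One of the six predictions has more than $\log^3n$ halvings in stages $1,\dots,J$. Name this pair $(a,c)$, and take $j=J+1$.
\item[Case III.] Otherwise some stage $1\le j\le J$ is a halving for none of the six.
By minimality of $\epsilon$, the triangle is not sparse at stage $j-1$.
Name it so that $\max(\hat p^{j-1}(a,c),\hat p^{j-1}(b,c))>\epsilon$.
\end{description}
Thus the starred labeling bounds the density from above, and in Case~III the other labeling bounds a conditional probability from below.
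There are $\tilde O(1)$ possibilities for $\epsilon$, $i$, $j$, the naming and the case.
We fix one, and start with the weight indicating that the seed is regular and leads to it.

Let $S=S_j$.
We add three things to the seed: a list $X^*$ of $\lceil k\rceil$ independent uniform vertices, a set $Y\subseteq[n]$ chosen by coins of rate $m/\sqrt n$, and coins $\sigma_{uv}$ of rate $1/\ell$ for the ordered pairs.

\begin{proc}
\textbf{Triangle Algorithm}
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Load the following data:\\
-- $\sG^j$ and $\sG^*$;\\
-- $\sC^*_w$ for $w\in X^*$, and $\sC^j_v,\sC^*_v$ for $v\in Y$;\\
-- $\sF^*_u$, $\sC^*_u$ and $(z^*_{uw})_{w\in X^*}$ for $u\in S$;\\
-- $z^*_{uv}$ for $(u,v)\in S^2$ with $\sigma_{uv}=1$.
\item Plant $a$, and then $b$, in $S$. If $x^*_{aw}x^*_{bw}=1$ for some $w\in X^*$, finish at position $ab$.
\item Plant $c$ in $Y$.
\item In two of the cases below, plant the coin $\sigma_{ab}$.
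\item Pass to a uniform vertex $c'$, with the weight supported on $c'=c$.
\item Finish in the setting of Section~\ref{sec:corr}, with $z_u=z_{uc'}$ and $D_0=(\sG^j,\sC^j_{c'})$.
\end{enumerate}
\end{proc}

In Step~6 we have $\hat p_u=\hat p^j(u,c')$ and $\eta_u=\hat p^{j-1}(u,c')$ for $u\in S$.
Call a pair of distinct vertices $(u,v)\in S^2$ \emph{unstable} if $\hat p_u$ is less than half of the value it has when $v$ is taken out of the pool.
This is determined by $D_0$.
We need two estimates, whose proofs come at the end of the section.

\begin{fact}\label{f:unstable}
The rate $\pi_j$ can be chosen so that the expected number of unstable pairs is $\tilde O(N)$.
\end{fact}

\begin{fact}\label{f:count}
Let $\alpha\le\beta$ be classes with $\beta\ge\epsilon/8$, and let $\gamma_{uv}=\Pr(y^*_{uv}=1\mid\sG^j)$.
Let $D_0$ determine sets $\Delta_u\subseteq S\setminus\{u\}$ of exposed vertices of class $\beta$, which are empty unless $u$ is exposed of class $\alpha$.
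\begin{enumerate}\setlength{\itemsep}{0pt}
\item If $r_{uv}>-1/2$ for all $v\in\Delta_u$, then $\E\sum_u\sum_{v\in\Delta_u}y^*_{uv}\,y_u\lesssim q^2$.
\item If $\gamma_0/2<\gamma_{uv}+1/n\le\gamma_0$ for all $v\in\Delta_u$ and a fixed $\gamma_0$, then $\E\sum_u\sum_{v\in\Delta_u}y^*_{uv}\,y_uh_u(y)/\bar h_u\lesssim q^2$.
\end{enumerate}
\end{fact}

\begin{theorem}\label{thm:tri}
\textsc{Triangle} has bounded error quantum query complexity $\tilde O(n^{123/100})$.
\end{theorem}
\begin{proof}
We show that every step costs $\tilde O(Q)$, using~\eqref{e:param} throughout.

\emph{Step 1.}
The parameters of the two labelings differ by constant factors.
By Lemma~\ref{l:labels}, the global data and the labels have price $\tilde O(Q+kq+m\sqrt n\,q+N\kappa)$.
These labels determine $\hat p^*$ on the remaining pairs.
The number of those pairs has second moment $O(N^2k^2)$, since $N/\ell=k$.
By Lemma~\ref{l:read} their bits have price $\tilde O(Nk\sqrt\epsilon)=\tilde O(Q)$.

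\emph{Step 2.}
Suppose that $u$ is not among the draws of stage $j$, which holds for $a$ and $b$.
Putting $u$ into $S$ adds its labels, its bits towards $X^*$, and the bits of its sampled pairs within the pool.
As in Step~1, these have price $\tilde O(\kappa)$.
So the two plantings cost $\tilde O(\sqrt n\,\kappa)$ and $\tilde O(\sqrt{mn}\,\kappa)$, and they leave a weight of norm at most $m$.
If $x^*_{aw}x^*_{bw}=1$ for some $w\in X^*$, agreement of the data forces $y_{ab}=0$.
Then \textbf{Guess} over $S^2$ finishes at cost $O(mN)=O(n)$.

\emph{Steps 3 and 4.}
Planting $c$ costs $\tilde O(m\sqrt n\,q)$ and leaves a squared norm of at most $m\sqrt n$.
Planting $\sigma_{ab}$ adds one bit of $S^2$, so its squared cost is $\tilde O(m\sqrt n\,N^2)$.
It multiplies the bound on the squared norm by $\ell$.

\emph{Step 5.}
The current weight $A$ vanishes unless $c\in Y$.
Let $\omega^c$ be the seed with $c$ put into $Y$.
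Add a uniform vertex $c'$ to the seed, add $\sC^j_{c'}$ and $\sC^*_{c'}$ to the data, and replace $A$ by
$$n\,\one[c'=c]\cdot\frac{m}{\sqrt n}\,A(x,\omega^c).$$
This leaves the matrix unchanged, and multiplies the squared norm by $m\sqrt n$.
Call the resulting data $D$.
The weight now has norm at most $m\sqrt n$ without Step~4, and at most $m\sqrt{n\ell}$ with it.

\emph{Step 6.}
Let $\cH$ consist of the pairs $(u,v)\in S^2$ such that $\hat p^*(u,c'),\hat p^*(v,c')\le2\epsilon$ and $z^*_{uw}z^*_{vw}=0$ for all $w\in X^*$.
We check~\eqref{e:wedge} as in~\cite{lg14}.
If a fraction $s$ of all vertices $w$ has $y^*_{uw}y^*_{vw}=1$, the pair contributes with probability at most $s(1-s)^k\le1/k$.
So the sum has mean $O(N^2/k)=O(q^2)$, and the weight is admissible.

Without Step~4, a cheap weight costs $\tilde O(m\sqrt n\,q)=\tilde O(Q)$.
With Step~4 we use Lemma~\ref{l:list} instead.
Suppose that $b\in\Delta_a$, for sets as in part~1 of Fact~\ref{f:count}, and take $\Gamma_u=\{v\in\Delta_u:\sigma_{uv}z^*_{uv}=1\}$.
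These sets are determined by $D$, and $b\in\Gamma_a$.
The coins $\sigma_{uv}$ are independent of everything in Fact~\ref{f:count}, so the squared cost is
\begin{equation}\label{e:planted}
\tilde O\big(m^2n\ell\,(N+q^2/\ell)\big)=\tilde O(Q^2).
\end{equation}
The same holds for a crowded pair and sets as in part~2, by the second part of Lemma~\ref{l:list}.
The cases below depend only on $x$ and on the seed after Step~2, so we can split the weight before deciding on Step~4.

In Case~I we have $\epsilon\le4p_0$, and Fact~\ref{f:sparse} applies to $U=\{u\in S:\hat p^*(u,c')\le2\epsilon\}$.

In Case~II the data determines, for each $u\in S$, whether $(u,c')$ had more than $\log^3n$ halvings in stages $1,\dots,J$.
By Lemma~\ref{l:mart} this has probability at most $n^{-10}$.
Lemma~\ref{l:list}, with $\Gamma_u=S$ for those $u$ and $\Gamma_u=\emptyset$ otherwise, shows that the weight is cheap.

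Consider Case~III.
The weight is cheap if $a$ or $b$ is wild (Lemma~\ref{l:pin}), if $\min(p_a,p_b)<p_0$ (Fact~\ref{f:sparse}), or if $(a,b)$ or $(b,a)$ is unstable (Lemma~\ref{l:list} and Fact~\ref{f:unstable}).
Assume none of these.
With $b$ taken out of the pool, $\hat p_a$ equals the value of $\hat p^j(a,c)$ before planting, because $a$ is not among the draws.
Stage $j$ was not a halving and $(a,b)$ is not unstable, so
$$\eta_a=\hat p^{j-1}(a,c)\le4\hat p_a\le8p_a .$$
The same holds for $b$.
Hence $a$ and $b$ are good, and $\max(p_a,p_b)\ge\epsilon/8$.
Split according to their classes, and exchange their names if necessary so that $\alpha\le\beta$. Then $\beta\ge\epsilon/8$.

If $r_{ab}>-1/2$, we perform Step~4 and apply~\eqref{e:planted} to the largest sets allowed in part~1 of Fact~\ref{f:count}.

If $r_{ab}\le-1/2$, split according to the power of two $\gamma_0$ with $\gamma_0/2<\gamma_{ab}+1/n\le\gamma_0$.
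Let $\cE$ be the set of pairs of distinct vertices of $S$ that satisfy this inequality.
Then $(a,b)$ is repulsive.
The hypothesis of Lemma~\ref{l:main} holds, since
$$\ell^3=n^{0.45}\epsilon^{-3/2}\ge\Lambda^2\quad\text{if }\epsilon\le n^{-0.06},\qquad
512\,\ell^4\beta^3\ge n^{0.6}\epsilon\ge\Lambda^2\quad\text{if }\epsilon\ge n^{-0.06}.$$
If $(a,b)$ is not crowded, that lemma shows that the weight is cheap.
If it is crowded, we perform Step~4 and apply~\eqref{e:planted} with part~2 of Fact~\ref{f:count}.

Adding up the $\tilde O(1)$ cases and applying Fact~\ref{f:minimax} completes the proof.
\end{proof}

\begin{proof}[Proof of Fact~\ref{f:unstable}]
The rates of the earlier stages are already fixed.
Consider $\Phi(\pi)=\sum_u\E(\ln\hat p^j(u,c')\mid u\in S)$ as a polynomial in the rate $\pi=\pi_j$.
Its derivative is the sum, over $u\ne v$, of the expected change of $\ln\hat p^j(u,c')$ when $v$ joins a pool containing $u$.
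This only adds data, so~\eqref{e:drop} gives
$$-\Phi'(\pi)\ge\frac16\sum_{u\ne v}\Pr\big((u,v)\text{ is unstable}\mid u,v\in S\big).$$
The values of $\Phi$ lie in an interval of length $n\ln(2n)$.
Hence some $\pi\in[1/m,2/m]$ has $-\Phi'(\pi)\le mn\ln(2n)$.
For this rate, the expected number of unstable pairs is at most $6\pi^2mn\ln(2n)\le24N\ln(2n)$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{f:count}]
Let $\sG^+$ be the data that $\sG^j$ becomes when $c'$ is appended to $X_{j,8\beta}$.
It determines $D_0$.
It also determines $y_u$ for every exposed $u$ with $p_u\le\beta$, because then $\hat p^{j-1}(u,c')\le8\beta$.
Put
$$\gamma^+_{uv}=\Pr(y^*_{uv}=1\mid\sG^+),\qquad\zeta_{uv}=\Big(\sqrt{\gamma^+_{uv}}-\sqrt{\gamma_{uv}}\Big)^2 .$$

Fix $S$ and $u,v\in S$.
Let $H_t$ be the expected binary entropy of $\gamma_{uv}$, in nats, when the list has length $t$.
Since $c'$ is uniform, $H_t-H_{t+1}$ is the expected relative entropy of a bit of mean $\gamma^+_{uv}$ with respect to a bit of mean $\gamma_{uv}$.
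Relative entropy dominates the squared Hellinger distance, so this is at least the mean of $\zeta_{uv}$ at length $t$.
Also $H_0\lesssim\epsilon$, because $\Pr(y^*_{uv}=1)\le2\epsilon$.
Averaging over the length gives
$$\E\,\zeta_{uv}\lesssim\epsilon\sqrt\beta/\kappa=\sqrt{\epsilon\beta}/k\lesssim\beta/k .$$
Below, all sums are over pairs with $v\in\Delta_u$. We have shown that $\E\sum\zeta_{uv}\lesssim\beta N^2/k=\beta q^2$.

If $y_uy_v=1$ for such a pair, then $\sG^+$ contains a path from $u$ to $v$ through $c'$.
Negative inputs have no triangle, so $\gamma^+_{uv}=0$.
We thus have the two inequalities
$$\gamma_{uv}y_uy_v\le\zeta_{uv},\qquad\gamma^+_{uv}\le2\gamma_{uv}+2\zeta_{uv} .$$

In part~1, $\E(y_uy_v\mid D_0)\ge p_up_v/2\ge\beta p_u/4$. Therefore
$$\E\sum y^*_{uv}y_u=\E\sum\gamma^+_{uv}y_u\le\frac8\beta\,\E\sum\gamma_{uv}y_uy_v+2\,\E\sum\zeta_{uv}\lesssim q^2 .$$

In part~2, let $f_u=y_uh_u(y)/\bar h_u$, which is determined by $\sG^+$.
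Since $\bar h_u\ge\beta|\Delta_u|/2$, we have $f_u\le2/\beta$ and $|\Delta_u|f_u\le(2/\beta)\,y_uh_u(y)$. Therefore
$$\E\sum y^*_{uv}f_u=\E\sum\gamma^+_{uv}f_u\le\frac{4\gamma_0}{\beta}\,\E\sum y_uy_v+\frac4\beta\,\E\sum\zeta_{uv}
\le\frac{12}\beta\,\E\sum\zeta_{uv}+\frac{8}{\beta n}\,\E\sum y_v .$$
The first term is $\tilde O(q^2)$. The second is $O(N^2/n)=O(q^2)$, because $p_v\le\beta$.
\end{proof}

\end{document}
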